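\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{contract}{Contract}
\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\Step}{\mathsf{Step}}
\newcommand{\Oracle}{\mathsf{Oracle}}
\newcommand{\Certify}{\mathsf{Certify}}
\setlist{nosep,leftmargin=*}

\title{A Quasipolynomial Algorithm for Contractions\\ in Unknown Smooth Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

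\begin{abstract}
We compute an $\eps$-approximate fixed point of a map on a convex subset of $\R^d$ that is nonexpansive in an \emph{unknown} norm, in time $(d\log(1/\eps))^{O(\log\log(1/\eps))}$ times a polynomial in the regularity constant of the norm. The only assumption on the norm is that its order of smoothness exceeds its order of uniform convexity. This holds for every smooth norm with a positively curved unit sphere, and such norms are dense among all norms. The algorithm solves a more general problem: it accelerates any iteration that never increases some hidden convex function with the same regularity. For that problem we prove that our running time is optimal among deterministic algorithms, up to the constant in the exponent, and that no quasipolynomial bound holds when the two orders are both equal to two.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\X\subset\R^d$ be convex and compact, and let $f:\X\to\X$ be nonexpansive in a norm $\norm{\cdot}$, that is,
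\[
  \norm{f(x)-f(y)}\le\norm{x-y}\qquad\text{for all }x,y\in\X .
\]
Brouwer's theorem gives a fixed point $x^*$. A point $x$ is an \emph{$\eps$-approximate fixed point} if $\norm{f(x)-x}\le\eps$. If $f$ is a $(1-\gamma)$-contraction then $x^*$ is unique~\cite{Ban22}, and we call $x$ an \emph{$\eps$-near fixed point} if $\norm{x-x^*}\le\eps$.

The classical iterations do not need to know the norm, but their number of steps is polynomial in $1/\eps$ or $1/\gamma$. The central question is whether this dependence can be made polylogarithmic. For $\ell_2$ this follows from the ellipsoid method~\cite{STW93,HKS99}. For $\ell_\infty$, Soleymani and Farina~\cite{SF26} gave a quasipolynomial algorithm, and a polynomial one then came out of OpenAI's work on linear programming~\cite{OAI26,Fea26}. Both $\ell_\infty$ algorithms depend on the coordinates of the cube.

Banach's theorem, however, is not about a particular norm, and the norm that makes an iteration contract often appears only in its analysis. Contraction in an unknown norm is also a barrier for computing correlated equilibria of concave games~\cite{ADF+26}. The known fast algorithms for unknown norms require a Euclidean norm in an unknown basis~\cite{ADF+26} or, more generally, that the gradient of a power of the norm lie in a given linear space of small dimension, such as the polynomials of fixed degree~\cite{DFZ26}. To our knowledge, no bound that is subpolynomial in $1/\eps$ and subexponential in $d$ was known for general smooth norms, even when the norm is given.

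\paragraph{Result and consequences.}
We replace the algebraic assumption by a regularity assumption. We write $|\cdot|$ for the Euclidean norm and $B(x,\rho)$ for closed Euclidean balls. A \emph{model of order $s$} is a polynomial map $T:\R^d\to\R^d$ of degree less than $s-1$, and $|T|$ is the Euclidean norm of its coefficient vector.

\begin{definition}\label{def:regular}
Let $q,s\ge2$ and $K\ge2$. A norm is \emph{$(q,s,K)$-regular} if $\Psi=\norm{\cdot}^q$ is differentiable and:
\begin{enumerate}[label={\normalfont(\roman*)}]
\item $|u|/K\le\norm u\le K|u|$ for all $u$;
\item $\Psi(v)\ge\Psi(u)+\ip{\nabla\Psi(u)}{v-u}+|v-u|^q/K$ for all $u,v$;
\item for each $u$ with $|u|=1$ there is a model $T$ of order $s$ with $|T|\le K$ and
$|\nabla\Psi(u+w)-T(w)|\le K|w|^{s-1}$ for all $|w|\le1/2$.
\end{enumerate}
\end{definition}

Condition (ii) is uniform convexity of power type $q$~\cite{Xu91}. Condition (iii) is Taylor's theorem for a norm of class $C^s$ away from the origin. Throughout, $\X$ is \emph{$K$-bounded}: it is given by a separation oracle and one of its points, it lies in $B(0,K)$, and it contains a ball of radius $1/K$. Logarithms are in base two.

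\begin{theorem}\label{thm:main}
Fix $2\le q<s$. Let $0<\eps\le1/2$, let $\X$ be $K$-bounded, and let $f:\X\to\X$ be nonexpansive in some $(q,s,K)$-regular norm. Without any access to the norm, the deterministic algorithm $\Solve(f,\eps)$ returns an $\eps$-approximate fixed point after at most
\[
  K^{C}\Bigl(d\log\frac K\eps\Bigr)^{C\log\log(K/\eps)}
\]
operations and evaluations of $f$, where $C$ depends only on $q$ and $s$.
\end{theorem}

For a $(1-\gamma)$-contraction we have $\gamma\norm{x-x^*}\le\norm{f(x)-x}$, which gives the following.

\begin{corollary}
If $f$ is a $(1-\gamma)$-contraction in such a norm, an $\eps$-near fixed point can be found within the same bound with $\eps$ replaced by $\gamma\eps$. In particular, the time is $\exp(O(\log^2d))$ when $K$, $\log(1/\gamma)$ and $\log(1/\eps)$ are polynomial in $d$.
\end{corollary}

The algorithm uses only the fact that $f$ never increases the distance to $x^*$. It is therefore best viewed as a strategy in the following game.

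\begin{problem}[Descent game]\label{prob:game}
A threshold $\delta\in(0,1/2]$ is public, and a differentiable function $V$ on $\X$ is secret. On a query $x\in\X$, the $\Oracle$ either concedes or returns a point $y\in\X$ with
\[
  |y-x|\ge\delta\qquad\text{and}\qquad V(y)\le V(x).
\]
We win by making a query on which it concedes.
\end{problem}

The $\Oracle$ reveals no values or gradients, and its answers may be almost tangent to the level sets of $V$. We always assume that
\begin{equation}\label{eq:uc}
  V(y)\ge V(x)+\ip{\nabla V(x)}{y-x}+|y-x|^q/K\qquad\text{for all }x,y\in\X .
\end{equation}
We call $V$ \emph{$(M,H)$-smooth on $S\subseteq\X$} if for each $x\in S$ there is a model $T_x$ of order $s$ with
\begin{equation}\label{eq:smooth}
  |T_x|\le H\qquad\text{and}\qquad|\nabla V(y)-T_x(y-x)|\le M|y-x|^{s-1}\quad\text{for all }y\in S .
\end{equation}

\begin{theorem}\label{thm:game}
Fix $2\le q<s$. If $\X$ is $K$-bounded and $V$ satisfies \eqref{eq:uc} and is $(K,K)$-smooth on $\X$, then the descent game can be won deterministically in time $K^{C}(d\log(K/\delta))^{C\log\log(K/\delta)}$, where $C$ depends only on $q$ and $s$.
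\end{theorem}

Neither the exponent nor the condition $s>q$ is an artifact of the method.

\begin{theorem}\label{thm:lower}
Let $\X=[-1,1]^d$, $q=2$ and $\delta=2^{-L}$, with $L$ sufficiently large. For a suitable $K=O(\sqrt d)$, every deterministic algorithm for the descent game under the assumptions on $V$ in Theorem~\ref{thm:game} needs
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $(dL)^{\Omega(\log L)}$ queries if $s=3$ and $\log L\le d\le2^{L^{1/4}}$;
\item $2^{\Omega(\sqrt L)}$ queries if $s=2$ and $d\ge\sqrt L$.
\end{enumerate}
\end{theorem}

\paragraph{Applications.}
Every $C^3$ norm whose square has a positive definite Hessian away from the origin is $(2,3,K)$-regular for some $K$, and these norms are dense among all norms. A concrete example outside the polynomial class is $(\norm{Qu}_p^2+|u|^2)^{1/2}$, for a fixed real $p>2$ and an unknown orthogonal matrix $Q$. It is regular with $q=2$, $s=\min\{p,3\}$ and $K=d^{O(1)}$. Theorem~\ref{thm:game} does not need a norm at all. For example, take $V$ to be the Bregman divergence $D_\omega(\cdot,x^*)$ of an unknown strongly convex potential $\omega$ with Lipschitz Hessian. The theorem then accelerates every iteration that does not increase this divergence.

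\paragraph{What is not proved.}
We do not settle the problem for all norms. Theorem~\ref{thm:main} does not cover $\ell_1$, $\ell_\infty$, or $\ell_p$ when $p$ is not an even integer. It also does not improve the polynomial algorithms in the cases where those apply. Theorem~\ref{thm:lower} concerns the descent game and is not a lower bound for nonexpansive maps. It shows that a polynomial version of Theorem~\ref{thm:main} would have to use more than the existence of a regular convex potential.

\section{Further Related Work}\label{sec:related}

Chen, Li and Yannakakis~\cite{CLY25} showed that polynomially many queries suffice for $\ell_\infty$, and Haslebacher, Lill, Schnider and Weber~\cite{HLSW25} extended this to every $\ell_p$. Neither algorithm selects its queries in polynomial time. Feodorov and Haslebacher~\cite{FH26} obtained the first subexponential running time for $\ell_\infty$. For contractions in arbitrary metrics given by circuits, the problem is $\mathsf{CLS}$-complete~\cite{DTZ18}.

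The closest work is that of Daskalakis, Farina and Zhang~\cite{DFZ26}. They run the ellipsoid-against-hope method~\cite{PR08} over a linear space of vector fields that contains the gradient of the potential. One level of our recursion is a local version of their method. The new difficulty is that no low-dimensional space contains our gradient. A local approximation is accurate enough only if the oracle already makes long steps, so the algorithm must produce those steps itself.

The plan of starting from an extremely weak guarantee and strengthening it by recursion comes from Soleymani and Farina~\cite{SF26}, though their mechanism is boosting and ours is not. Subroutines that optimize inside a small ball also appear in convex optimization~\cite{CJJ+20}, where the objective can be evaluated. Our lower bound hides coarse information behind a fine search, as in the lower bounds for Tarski fixed points~\cite{EPRY20,CGL+26}.

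\section{Preliminaries and Notation}\label{sec:prelim}

As in~\cite{SF26,DFZ26}, we count unit-cost operations on real numbers and oracle calls. The operations include real powers, which we use only for radii and lengths. Except in Section~\ref{sec:lower}, $2\le q<s$ are fixed, hidden constants may depend on them, and ``model'' means model of order $s$. Models form a Euclidean space of dimension $d^{O(1)}$, and $|T(w)|\le|T|(1+|w|)^s$. We identify a linear functional on this space with its coefficient vector.

Our only external tool is the ellipsoid method with accuracy certificates.

\begin{lemma}[Nemirovski, Onn and Rothblum~\cite{NOR10}]\label{lem:cert}
Let $Z\subset\R^n$ be a convex compact set, given by a separation oracle, that lies in a known ball of radius $R$ and contains a ball of radius $r$. Suppose that each query $z\in Z$ is answered by a vector $G(z)$ with $|G(z)|\le A$. For any $\eta>0$, a deterministic procedure $\Certify$ finds queried points $z_i\in Z$ and weights $\lambda_i\ge0$ summing to one such that
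\[
  \sum_i\lambda_i\ip{G(z_i)}{z_i-z}\le\eta\qquad\text{for all }z\in Z .
\]
Its number of queries and operations is polynomial in $n$ and $\log(2+R/r+RA/\eta)$.
\end{lemma}

The lemma does not require $G$ to be continuous or monotone, and we rely on this.

\section{Algorithm Overview}\label{sec:overview}

To find a fixed point we play the descent game with
\begin{equation}\label{eq:V}
  V(x)=\norm{x-x^*}^q,\qquad\delta=\eps/K .
\end{equation}
The $\Oracle$ concedes if $|f(x)-f^0(x)|<\delta$, where $f^0(x)=x$, and otherwise returns $f(x)$. It is valid because $\norm{f(x)-x^*}\le\norm{x-x^*}$, and \eqref{eq:uc} is condition (ii) of Definition~\ref{def:regular}. A point on which it concedes is an $\eps$-approximate fixed point by condition (i).

An answer of the $\Oracle$ may have length as small as $\delta$. Our main subroutine, $\Step$, turns such answers into one step whose length is an inverse-polynomial fraction of the distance to $x^*$. Polynomially many of these steps halve that distance.

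\subsection{Steps}

The subroutine takes parameters $M,H>0$, which stay fixed throughout its recursion. Put
\begin{equation}\label{eq:params}
  \kappa=\frac{2^{-q-1}}{K},\qquad
  \rho_*=\Bigl(\frac{\kappa}{8M}\Bigr)^{1/(s-q)},\qquad
  \rho_0=4^{-s/(s-q)}\rho_* .
\end{equation}
If the $\Oracle$ ever concedes, the whole computation stops and outputs that query. All statements below concern runs in which this does not happen.

\begin{contract}\label{con:step}
For $x\in\X$ and $0<\rho\le\rho_0$, the call $\Step(x,\rho)$ returns a point $x^+\in\X\cap B(x,\rho)$. If $V$ is $(M,H)$-smooth on $\X\cap B(x,\rho)$, then also
\[
  V(x^+)\le V(x)-\kappa\rho^q .
\]
\end{contract}

The first sentence holds with no smoothness assumption. This matters because the function in \eqref{eq:V} need not be smooth at $x^*$. Algorithm~\ref{alg:solve} is the outer loop.

\begin{algorithm}[ht]
\caption{$\Solve(f,\eps)$}\label{alg:solve}
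\KwIn{A map $f:\X\to\X$, the constant $K$, and a tolerance $\eps$.}
\KwOut{An $\eps$-approximate fixed point.}
$x\gets$ the given point of $\X$;\quad $r\gets2K^2$;\quad $H\gets K(16K/\eps)^s$\;
\While(\tcp*[f]{Invariant: $\norm{x-x^*}\le r$}){$r>\eps/2$}{
  $M\gets K(8K/r)^{s-q}$, and define $\rho_0$ by \eqref{eq:params}\;
  \For{$\lceil r^q/(\kappa\rho_0^q)\rceil$ times}{$x\gets\Step(x,\rho_0)$\;}
  $r\gets r/2$\;
}
\KwRet $x$\;
\end{algorithm}

\subsection{Overview of the Step Construction}

Two quantities govern the recursion. A step of radius $\rho'$ lowers $V$ by about $(\rho')^q$. On a ball of radius $\rho$, a model predicts changes in $V$ with error about $\rho^s$. Steps of radius $\rho'\approx\rho^{s/q}$ are therefore long enough to give valid linear constraints on the unknown model. We show that polynomially many such constraints produce a step of radius $\rho$. Since $s>q$, each level multiplies $\log(1/\rho)$ by a constant greater than one. After $O(\log\log(1/\delta))$ levels the radius falls below $\delta$, where one answer of the $\Oracle$ suffices.

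\section{Constructing Thin Steps}\label{sec:thin}

\begin{lemma}\label{lem:thin}
Let $0<\rho\le\delta/2$, $y=\Oracle(x)$ and $x^+=x+\rho(y-x)/|y-x|$. Then $x^+\in\X\cap B(x,\rho)$ and $V(x^+)\le V(x)-\kappa\rho^q$.
\end{lemma}

\begin{proof}
We have $x^+=(1-\theta)x+\theta y$ with $\theta=\rho/|y-x|\le1/2$. Let $g=\nabla V(x^+)$. By \eqref{eq:uc},
\[
  V(x)\ge V(x^+)+\ip{g}{x-x^+}+\rho^q/K,\qquad
  V(y)\ge V(x^+)+\ip{g}{y-x^+}.
\]
Average these with weights $1-\theta$ and $\theta$, so that the linear terms cancel. Since $V(y)\le V(x)$, we get $V(x)\ge V(x^+)+\rho^q/(2K)$, and $\kappa\le1/(2K)$.
\end{proof}

\section{Amplifying Thin Steps}\label{sec:amplify}

\paragraph{A naive attempt.}
One could replace $\nabla V$ by its Taylor polynomial on a ball of radius $\rho$ and apply~\cite{DFZ26} directly to the answers of the $\Oracle$. The Taylor error must then be smaller than the gain of one thin step. This forces $\rho^s\lesssim\delta^q$, so the number of steps is still a power of $1/\delta$. To recurse, the procedure must instead \emph{output} the kind of guarantee that it consumes. It must produce a single point that improves $V$, although it can never compare two values of $V$.

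\subsection{Algorithm}

Algorithm~\ref{alg:step} uses $\Certify$ in two roles. One run searches the space of models. For each proposed model, a second run finds an approximate equilibrium $\bar y$ of that model in the ball. If $\bar y$ is near the center, a recursive call improves on it, which refutes the model. If $\bar y$ is far from the center, it becomes a candidate output. The true model cannot be refuted, so the final certificate must put weight on candidates. Their weighted average is the step.

\begin{algorithm}[ht]
\caption{$\Step(x,\rho)$}\label{alg:step}
\KwIn{A point $x\in\X$ and a radius $0<\rho\le\rho_0$.}
\KwOut{A point satisfying Contract~\ref{con:step}.}
\lIf{$\rho\le\delta/2$}{\KwRet the point $x^+$ of Lemma~\ref{lem:thin}}
$\eta\gets M\rho^s$;\quad $\rho'\gets(8\eta/\kappa)^{1/q}$;\quad $S\gets\X\cap B(x,\rho)$\;
Start $\Certify$ with accuracy $\eta$ on the ball of models $\{T:|T|\le H\}$\;
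\ForEach{model $T_t$ that it queries}{
  Run $\Certify$ with accuracy $\eta$ on $S$ with $G(y)=T_t(y-x)$, obtaining $(y_{ti},\lambda_{ti})_i$\;
  $\bar y_t\gets\sum_i\lambda_{ti}y_{ti}$\;
  \eIf{$|\bar y_t-x|\le\rho/2$}{$z_t\gets\Step(\bar y_t,\rho')$\tcp*[r]{Round $t$ is central}}{$z_t\gets x$\tcp*[r]{Round $t$ is peripheral}}
  Answer with the linear functional $\ell_t(T)=\sum_i\lambda_{ti}\ip{T(y_{ti}-x)}{z_t-y_{ti}}$\;
}
Let $(\pi_t)$ be the returned weights, $P$ the set of peripheral rounds, and $\Pi\gets\sum_{t\in P}\pi_t$\;
\leIf{$\Pi=0$}{\KwRet $x$}{\KwRet $\Pi^{-1}\sum_{t\in P}\pi_t\bar y_t$}
\end{algorithm}

By \eqref{eq:params}, the radius of a recursive call satisfies
\begin{equation}\label{eq:radius}
  \frac{\rho'}{\rho_*}=\Bigl(\frac{\rho}{\rho_*}\Bigr)^{s/q},
  \qquad\text{and hence}\qquad
  \frac{\rho'}{\rho}=\Bigl(\frac{\rho}{\rho_*}\Bigr)^{(s-q)/q}\le4^{-s/q}\le\frac12 .
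\end{equation}
In particular, the recursion terminates.

\subsection{Correctness}

\begin{lemma}\label{lem:correct}
$\Step$ satisfies Contract~\ref{con:step}.
\end{lemma}

\begin{proof}
We use induction on the height of the recursion. The base case is Lemma~\ref{lem:thin}.

\emph{Containment.} In a central round, \eqref{eq:radius} gives $\X\cap B(\bar y_t,\rho')\subseteq S$, so $z_t\in S$ by induction. In a peripheral round, $z_t=x\in S$. The output is either $x$ or a convex combination of points of $S$. This proves the unconditional part of the contract.

\emph{The certificate.} Since $z_t\in S$, the run of $\Certify$ on $S$ gives $\ell_t(T_t)\ge-\eta$. The run on models gives $\sum_t\pi_t(\ell_t(T_t)-\ell_t(T))\le\eta$ whenever $|T|\le H$. Together,
\begin{equation}\label{eq:certificate}
  \sum_t\pi_t\ell_t(T)\ge-2\eta\qquad\text{for every model with }|T|\le H .
\end{equation}

\emph{The true model.} Now assume that $V$ is $(M,H)$-smooth on $S$, and let $T_x$ be the model in \eqref{eq:smooth}. Replacing $T_x(y_{ti}-x)$ by $\nabla V(y_{ti})$ changes $\ell_t(T_x)$ by at most $M\rho^{s-1}\cdot2\rho=2\eta$. Therefore
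\begin{align}
  \ell_t(T_x)
  &\le\sum_i\lambda_{ti}\ip{\nabla V(y_{ti})}{z_t-y_{ti}}+2\eta\notag\\
  &\le\sum_i\lambda_{ti}\bigl(V(z_t)-V(y_{ti})-|z_t-y_{ti}|^q/K\bigr)+2\eta\notag\\
  &\le V(z_t)-V(\bar y_t)-|z_t-\bar y_t|^q/K+2\eta .\label{eq:true}
\end{align}
The second line uses \eqref{eq:uc}, and the third uses convexity of $V$ and of $|\cdot|^q$.

In a central round, smoothness on $S$ implies smoothness on the ball of the recursive call. By induction, $V(z_t)\le V(\bar y_t)-\kappa(\rho')^q=V(\bar y_t)-8\eta$. Hence \eqref{eq:true} gives
\begin{equation}\label{eq:central}
  \ell_t(T_x)\le-6\eta .
\end{equation}
In a peripheral round, $z_t=x$ and $|x-\bar y_t|^q/K\ge(\rho/2)^q/K=2\kappa\rho^q$. Hence \eqref{eq:true} gives
\begin{equation}\label{eq:peripheral}
  \ell_t(T_x)\le V(x)-V(\bar y_t)-2\kappa\rho^q+2\eta .
\end{equation}

\emph{The output.} Substitute \eqref{eq:central} and \eqref{eq:peripheral} into \eqref{eq:certificate} with $T=T_x$:
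\[
  -2\eta\le-6\eta(1-\Pi)+\sum_{t\in P}\pi_t\bigl(V(x)-V(\bar y_t)\bigr)-\Pi(2\kappa\rho^q-2\eta).
\]
This is false when $\Pi=0$, so $\Pi>0$. Bounding $-6\eta(1-\Pi)$ by $-2\eta(1-\Pi)$ and rearranging gives
\[
  \frac1\Pi\sum_{t\in P}\pi_t\bigl(V(x)-V(\bar y_t)\bigr)\ge2\kappa\rho^q-4\eta\ge\kappa\rho^q ,
\]
where the last inequality uses $4\eta=\kappa(\rho')^q/2\le\kappa\rho^q$. By convexity of $V$, the returned average satisfies $V(x^+)\le V(x)-\kappa\rho^q$.
\end{proof}

\subsection{Complexity of $\Step$}

\begin{lemma}\label{lem:cost}
Let $\Gamma=\max\{4,K,H,M,1/M,1/\delta\}$. Whether or not $V$ is smooth, a call to $\Step$ takes at most $(d\log\Gamma)^{O(\log\log\Gamma)}$ operations and oracle calls.
\end{lemma}

\begin{proof}
In a call that is not a base case, $\delta/2<\rho\le\rho_*\le\Gamma^{O(1)}$. So $\rho$, $\eta$ and their reciprocals are at most $\Gamma^{O(1)}$. Shrinking $\X$ toward $x$ by the factor $\min\{1,\rho/(2K)\}$ shows that $S$ contains a ball of radius $\Gamma^{-O(1)}$. The vectors given to $\Certify$ have norm at most $H(1+\rho)^s$ in the runs on $S$, and at most $2\rho(1+\rho)^s$ in the run on models. By Lemma~\ref{lem:cert}, the call makes $(d\log\Gamma)^{O(1)}$ recursive calls and as many other operations.

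By \eqref{eq:radius} and $\rho_0\le\rho_*/4$, the radius at depth $j$ is at most $4^{-(s/q)^j}\rho_*$. This is at most $\delta/2$ for some $j=O(\log\log\Gamma)$, which bounds the depth.
\end{proof}

\subsection{Complexity of $\Solve$}

\begin{proof}[Proof of Theorem~\ref{thm:game}]
Take $M=H=K$, so that $\rho_0=K^{-O(1)}$, and repeat $x\gets\Step(x,\rho_0)$. Since $|\nabla V(x)|=|T_x(0)|\le K$, the function $V$ varies by at most $2K^2$ on $\X$. By Lemma~\ref{lem:correct}, each step lowers $V$ by $\kappa\rho_0^q$. So the $\Oracle$ concedes within $K^{O(1)}$ steps, and Lemma~\ref{lem:cost} bounds the cost of each.
\end{proof}

For norms, it remains to handle the singularity at $x^*$.

\begin{lemma}\label{lem:far}
In an iteration of the main loop of $\Solve$, we have $\rho_0=cr$, where $c=K^{-O(1)}$ does not depend on $r$ and $c\le1/(32K)$. If $x\in\X$ and $\norm{x-x^*}\ge r/4$, then the function $V$ in \eqref{eq:V} is $(M,H)$-smooth on $\X\cap B(x,\rho_0)$.
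\end{lemma}

\begin{proof}
The choice of $M$ gives $\rho_*=\frac r{8K}\bigl(\frac\kappa{8K}\bigr)^{1/(s-q)}\le\frac r{8K}$, and $\rho_0\le\rho_*/4$. This proves the first claim.

Let $x',y\in\X\cap B(x,\rho_0)$, and put $u=x'-x^*$, $\sigma=|u|$ and $w=y-x'$. Then
\[
  2K\ge\sigma\ge\frac r{4K}-\frac r{32K}\ge\frac r{8K},
  \qquad
  |w|\le\frac r{16K}\le\frac\sigma2 .
\]
Let $T$ be the model of Definition~\ref{def:regular}(iii) at $u/\sigma$, and define $T_{x'}(w)=\sigma^{q-1}T(w/\sigma)$. Since $\nabla\Psi$ is homogeneous of degree $q-1$,
\[
  |\nabla V(y)-T_{x'}(w)|\le K\sigma^{q-s}|w|^{s-1}\le M|w|^{s-1}.
\]
Each coefficient of $T$ is multiplied by a power of $\sigma$ with exponent in $[-s,s]$. Since $r>\eps/2$, both $\sigma$ and $1/\sigma$ are at most $16K/\eps$. Hence $|T_{x'}|\le H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the $\Oracle$ concedes, the output is an $\eps$-approximate fixed point. Otherwise, we claim that $\norm{x-x^*}\le r$ at the start of each iteration of the main loop. This holds initially, because $\X$ has Euclidean diameter at most $2K$. Fix an iteration, and consider one call to $\Step$.
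\begin{itemize}
\item If $\norm{x-x^*}\ge r/4$, then $V$ drops by at least $\kappa\rho_0^q$, by Lemmas~\ref{lem:correct} and~\ref{lem:far}.
\item If $\norm{x-x^*}<r/4$, then the unconditional part of the contract shows that the new point is within $r/4+K\rho_0\le r/2$ of $x^*$.
\end{itemize}
Thus the iterate never leaves the set $\{\norm{x-x^*}\le r/2\}$ after entering it. Since $0\le V\le r^q$ at the start, it enters within $\lceil r^q/(\kappa\rho_0^q)\rceil$ calls. This proves the claim. When the loop ends, $\norm{x-x^*}\le\eps/2$, and so $\norm{f(x)-x}\le\eps$.

There are $O(\log(K/\eps))$ iterations, each with $\lceil1/(\kappa c^q)\rceil=K^{O(1)}$ calls. Lemma~\ref{lem:cost} applies to each call with $\Gamma=(K/\eps)^{O(1)}$, which gives the stated bound.
\end{proof}

\section{Lower Bounds for the Descent Game}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. The variables are split into blocks of decreasing scale, and the best value of each block depends on the block before it. The adversary gives new information about a block only after all finer blocks have been searched. It then restarts those searches.

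Write $s=2+\alpha$ with $\alpha\in\{0,1\}$. Choose positive integers $k,m,b$ with $D\coloneqq km\le d$. The first $D$ coordinates of $x$ form blocks $x_1,\dots,x_k\in\R^m$. Put $N=(mb)^k$ and $\Lambda=6N$. For a sufficiently large absolute constant $C_0$, define
\begin{equation}\label{eq:scales}
  w_1=1,\qquad a_j=\frac{w_j^{1+\alpha}}{C_0D^4},\qquad w_{j+1}=\frac{a_j}{8\Lambda^{b}}\qquad(1\le j\le k).
\end{equation}
We show that if $\delta\le w_{k+1}$, then the adversary can answer $N-1$ queries without conceding. We may assume that no query is repeated.

\subsection{The Adversary}

For each level $j$, the adversary keeps a box $W_j\subseteq[0,a_j]^m$, called a \emph{window}. To \emph{refine} one side of $W_j$, it cuts the middle half of that side into $N$ equal intervals. Fewer than $N$ queries have been made, so one of these intervals has the corresponding coordinate of no query in its interior. The new side is the middle third of that interval. Its length is $1/\Lambda$ times the old length, and it is at least this new length away from the corresponding coordinate of every query so far.

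A \emph{phase} at level $j$ starts from $[0,a_j]^m$ and makes up to $mb$ refinements, cycling through the $m$ sides. The first refinement is made immediately. If $j<k$, each refinement ends the current phase at level $j+1$ and starts a new one. We call the window produced by that refinement the \emph{parent} of the new phase. There is a single phase at level $1$, which starts before the first query.

The adversary handles a query $x$ as follows.
\begin{enumerate}
\item If $x_j\in W_j$ for every $j$, it records $x$ as a query and refines at the deepest level whose phase has a refinement left.
\item It takes the least $j$ with $x_j\notin W_j$, and a coordinate $i$ in which $x_j$ is outside $W_j$. It returns the point obtained by moving $x_{j,i}$ by $\delta$ toward $W_j$.
\end{enumerate}
The levels behave as a $k$-digit counter in base $mb$, so the first step can be carried out $N-1$ times. After it, $x$ is outside the refined window, so the second step is always possible.

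Each side is refined at most $b$ times in a phase. By \eqref{eq:scales}, this gives two facts.
\begin{enumerate}[label=(W\arabic*)]
\item Every side of a level-$j$ window has length at least $8w_{j+1}$.
\item When it is created, a level-$j$ window is at $\ell_\infty$ distance at least $8w_{j+1}$ from the $j$th block of every query made so far.
\end{enumerate}

\subsection{The Hidden Function}

After the $N-1$ queries, define the \emph{value} of each phase to be the center of its last window. Let $c_1$ be the value of the level-$1$ phase. For $j\ge2$ and $z\in\R^m$, let $\tilde c_j(z)$ be the value of the last level-$j$ phase whose parent is within $\ell_\infty$ distance $w_j$ of $z$, or $0$ if there is none. Fix a smooth probability density supported in $[-1,1]$. Let $c_j$ be the convolution of $\tilde c_j$ with the $m$-fold product of this density, scaled to $[-w_j,w_j]^m$.

Fix also a smooth $\phi:\R\to[-2,2]$ with bounded derivatives, such that $0\le\phi'\le1$ and $\phi(t)=t$ on $[-1,1]$. Define
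\[
  V(x)=\frac12|x|^2-\sum_{j=1}^kG_j(x),\qquad
  G_j(x)=\sum_{i=1}^m c_{j,i}(x_{j-1})\,w_j\,\phi(x_{j,i}/w_j),
\]
where $c_1(x_0)$ means the constant $c_1$.

\begin{lemma}\label{lem:hard regular}
We have $\frac12I\preceq\nabla^2V\preceq2I$. If $\alpha=1$, then $\nabla^2V$ is $1$-Lipschitz. For $j<k$, every first partial derivative of $G_{j+1}$ has absolute value at most $w_{j+1}$.
\end{lemma}

\begin{proof}
The components of $\tilde c_j$ lie in $[0,a_j]$. So their convolutions have partial derivatives of order $\nu\le3$ bounded by $O(a_jw_j^{-\nu})$, with a constant independent of $m$. Hence every partial derivative of $G_j$ of order $\nu\in\{1,2,3\}$ is $O(ma_jw_j^{1-\nu})$. For large $C_0$, the case $\nu=1$ gives the last claim.

Each variable occurs in at most two of the $G_j$. By \eqref{eq:scales}, the second partial derivatives of $\sum_jG_j$ are therefore $O(1/(C_0D^3))$, and so are the third when $\alpha=1$. There are at most $D^3$ of each, which gives the other two claims.
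\end{proof}

Thus $V$ satisfies \eqref{eq:uc} with $q=2$ for any $K\ge4$. Its Taylor polynomials show that it is $(K,K)$-smooth of order $2+\alpha$ on $[-1,1]^d$ for some $K=O(\sqrt d)$.

\begin{lemma}\label{lem:hard valid}
If $\delta\le w_{k+1}$, every answer $y$ to a query $x$ satisfies $y\in[-1,1]^d$, $|y-x|=\delta$ and $V(y)\le V(x)$.
\end{lemma}

\begin{proof}
Suppose that the answer moved coordinate $(j,i)$. Let $\xi$ be the value of the level-$j$ phase that was current when the answer was given.

We first show that $c_j(x_{j-1})=\xi$. This is clear for $j=1$. For $j\ge2$, the block $x_{j-1}$ lies in the parent of that phase. By (W2), it is at distance at least $8w_j$ from the parent of every later level-$j$ phase. So $\tilde c_j=\xi$ on the cube of radius $w_j$ around $x_{j-1}$, and convolution preserves this value.

Next, the $i$th side of the last window of the phase either equals the $i$th side of the current window or lies in its middle half. Since $x_{j,i}$ is outside the current side, (W1) gives $|x_{j,i}-\xi_i|\ge2w_{j+1}$. The answer moves $x_{j,i}$ toward $\xi_i$ by $\delta\le w_{j+1}$, so it stays in the cube.

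Let $\tau$ be the sign of $x_{j,i}-\xi_i$. With the convention $G_{k+1}=0$,
\[
  \frac{\partial V}{\partial x_{j,i}}
  =\bigl(x_{j,i}-\xi_i\,\phi'(x_{j,i}/w_j)\bigr)-\frac{\partial G_{j+1}}{\partial x_{j,i}} .
\]
If $|x_{j,i}|\le w_j$, the bracket equals $x_{j,i}-\xi_i$. Otherwise, since $0\le\xi_i\le a_j\le w_j/2$, the bracket has sign $\tau$ and absolute value at least $w_j/2\ge2w_{j+1}$. In both cases, Lemma~\ref{lem:hard regular} gives $\tau\,\partial V/\partial x_{j,i}\ge w_{j+1}$. Using $\nabla^2V\preceq2I$, we conclude that
\[
  V(y)\le V(x)-\delta w_{j+1}+\delta^2\le V(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let the $\Oracle$ concede at every point that was not queried. By Lemmas~\ref{lem:hard regular} and~\ref{lem:hard valid}, this is a valid instance on which the algorithm needs at least $N$ queries, provided that $\log(1/w_{k+1})\le L$. From \eqref{eq:scales},
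\[
  \log\frac1{w_{j+1}}=(1+\alpha)\log\frac1{w_j}+b\log(6N)+O(\log(2D)).
\]

For (a), take $\alpha=1$, $k=\lfloor\frac14\log L\rfloor$, $b=\lceil L^{1/4}\rceil$ and $m=\lfloor d/k\rfloor$. Then
\[
  \log(1/w_{k+1})=O\bigl(2^kbk\log(db)\bigr)=O(L^{3/4}\log L),
\]
which is at most $L$ for large $L$. The number of queries is $N=(mb)^k=(dL)^{\Omega(\log L)}$.

For (b), take $\alpha=0$, $m=1$, $b=2$ and $k=\lfloor c\sqrt L\rfloor$. Then $\log(1/w_{k+1})=O(k^2)$, which is at most $L$ for a small enough constant $c\le1$. The number of queries is $N=2^k=2^{\Omega(\sqrt L)}$.
\end{proof}

\end{document}
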